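# Decoding Reed-Solomon Codes Beyond Three Quarters of the Minimum Distance is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract**

A Reed-Solomon code of length $n$ and minimum distance $d$ can be decoded efficiently from fewer than $d/2$ errors, and interpolation always finds a codeword within distance $d-1$. Guruswami and Vardy proved in 2004 that decoding at radius $d-2$ is NP-hard, and asked for hardness at a smaller radius. The later NP-hardness results still require radius $(1-o(1))d$. We prove that decoding at radius $\rho d$ is NP-complete for every fixed rational $\rho\in(3/4,1)$, even when $d\geqslant n^{1-\varepsilon}$. The reduction is deterministic. It also shows that the distance to a Reed-Solomon code is NP-hard to approximate within some constant factor, and that the hardness survives unlimited preprocessing. At every constant rate it gives NP-hardness at $n^{1-\varepsilon}$ below the covering radius, where the previous bound was $n^{1/2-\varepsilon}$.

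# 1. Introduction

How many errors can be corrected efficiently in a Reed-Solomon code? For a set $\mathcal D$ of $n$ elements of $\mathbb F_q$, let

$$\mathbb C_q(\mathcal D,k)\stackrel{\rm def}{=}\{(f(x))_{x\in\mathcal D}\ :\ f\in\mathbb F_q[X],\ \deg f<k\}.$$

This code has minimum distance $d=n-k+1$ and covering radius $d-1$. Write $\operatorname{dist}(\underline y,\mathbb C)$ for the Hamming distance from $\underline y$ to a nearest codeword of $\mathbb C$. Each rational constant $\rho\in(0,1)$ defines a decision problem.

**Problem:** BOUNDED-DISTANCE DECODING OF REED-SOLOMON CODES (BDD-RS($\rho$))
**Instance:** A finite field $\mathbb F_q$, a set $\mathcal D\subseteq\mathbb F_q$ of size $n$, an integer $k$, and a vector $\underline y\in\mathbb F_q^n$.
**Question:** Is $\operatorname{dist}(\underline y,\mathbb C_q(\mathcal D,k))\leqslant\rho d$?

The field is given by an irreducible polynomial over its prime field, so an instance has size polynomial in $n$ and $\log q$.

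For $\rho<1/2$ the problem is solved by classical algorithms [17]. The algorithm of Guruswami and Sudan [12] reaches the radius $n-\sqrt{n(n-d)}$, which is $(1/2+o(1))d$ when $d=o(n)$. Recent algorithms [5, 14, 15] go further over prime fields and come within $\varepsilon n$ of the covering radius, for fixed $\varepsilon>0$. That guarantee says nothing when $d=o(n)$.

On the other side, Guruswami and Vardy [13] proved NP-hardness one step below the covering radius. They posed hardness at a smaller radius as an open problem. Gandikota, Ghazi, and Grigorescu [11] increased the gap from $1$ to $\Omega(\log n/\log\log n)$. Wan and Zhang [19] recently increased it to $n^{\alpha}$ for every $\alpha<1/2$, at rate tending to $1/2$. In all three results the radius is $(1-o(1))d$, so none gives hardness of BDD-RS($\rho$) for any $\rho<1$. By contrast, general linear codes are hard to decode at radius $(1/2+\varepsilon)d$ under randomized reductions [10].

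In this paper we prove that **BDD-RS($\rho$) is NP-complete for every $\rho\in(3/4,1)$**. More strongly, it is NP-hard to distinguish distance at most $\rho d$ from distance greater than $(\rho+c)d$, where $c>0$ depends only on $\rho$. To our knowledge, this is also the first proof that the nearest codeword problem for Reed-Solomon codes has no polynomial-time approximation scheme unless $\mathrm P=\mathrm{NP}$. The hard codes are simple: their evaluation set is a union of three cosets of the multiplicative group of a subfield.

Here is the idea. The received word is a polynomial $Y$ of degree $k+g-1$. A nearby codeword $f$ makes $Y-f$ nearly split over $\mathcal D$, and the degree of the leftover factor determines the distance. Each of the three cosets is fixed pointwise by its own twisted Frobenius map. A mixed difference with respect to these three maps therefore cancels the unknown agreement set. What remains forces the roots of the leftover factor to come from a cover, by coordinate planes, of prescribed cells in a three-dimensional grid. Such a cover is a vertex cover of a tripartite graph. Conversely, each coset can compensate for the planes of one direction, at a price of about $g$ errors. This gives about $3g$ errors in a code of distance about $4g$.

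Several ingredients come from earlier work. Cheng and Wan [7, 8] represented residue classes of polynomials as products of distinct linear factors, and so derived hardness of Reed-Solomon decoding from the discrete logarithm problem. Their parameters include agreement a constant factor above the dimension. Wan and Zhang [19] brought into an NP-hardness proof a fixed pool of points that can complete any prescribed power sums. We use this idea, and a point count recorded in their paper. Decomposing a function on a cyclic group into functions constant on cosets is familiar from the study of vanishing sums of roots of unity [9]. The new step is to use three pools with commuting symmetries, so that the pools themselves enforce the constraints of the instance. Superpolynomial lower bounds on list size are known at smaller radii [2, 3], but they do not imply that finding one close codeword is hard.

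The main result (Theorem 7) is proved in Section 2. Section 3 extends it to decoders that may preprocess the code. Section 4 treats constant and vanishing rates and lists what remains open.

# 2. BDD-RS is NP-complete

We reduce from a gap version of vertex cover. Let $\operatorname{vc}(G)$ be the size of a smallest vertex cover of a graph $G$.

**Problem:** GAP TRIPARTITE VERTEX COVER
**Instance:** A tripartite graph $G$ with parts $V_1,V_2,V_3$ and $\nu$ vertices, and an integer $0\leqslant\tau\leqslant\nu$.
**Question:** Is $\operatorname{vc}(G)\leqslant\tau$ (a YES instance), or is $\operatorname{vc}(G)\geqslant\tau+\eta\nu$ (a NO instance)?

There is an absolute constant $\eta>0$ for which this promise problem is NP-hard. Indeed, the corresponding problem for cubic graphs is NP-hard [1, 4]. Subdividing every edge of a cubic graph twice makes it tripartite, multiplies the number of vertices by four, and increases $\operatorname{vc}$ by exactly the original number of edges.

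Fix an integer $\lambda\geqslant4$ and a prime $e\geqslant5$. These are constants, to be chosen later, and we assume that $\nu$ is large in terms of them. The following procedure converts $\{G,\tau\}$ into a code, a target vector $\underline y$, and a radius $w$.

**A. COMPUTING THE INTEGER PARAMETERS:** Let $m$ be the least integer greater than $\nu$ with $m\equiv2\pmod{2e}$. Put

$$(m_1,m_2,m_3)=(m-1,\,m,\,m+1),\qquad M=m_1m_2m_3,\qquad L=\lambda M.$$

The $m_a$ are pairwise coprime, and $e$ does not divide $M$. Let $p$ be the least prime with $p\equiv1\pmod{(2L)^{12\lambda}}$, and put

$$Q=p^e,\qquad N=\frac{Q-1}{p-1},\qquad \Delta=NM,\qquad g=NL=\lambda\Delta,\qquad n=3(Q-1),\qquad q=Q^M.$$

Since $N\equiv e\pmod M$, we have $\gcd(N,M)=1$. Also $p\nmid N$.

Let $\mathcal G=\mathbb Z_{m_1}\times\mathbb Z_{m_2}\times\mathbb Z_{m_3}$, and identify each $V_a$ with a subset of $\mathbb Z_{m_a}$. Call a cell $c=(c_1,c_2,c_3)\in\mathcal G$ **marked** if, for some $a\neq b$, the coordinates $c_a$ and $c_b$ are vertices of $V_a$ and $V_b$ joined by an edge. Let $B$ be the set of marked cells, and put

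$$s=g+N|B|-\left\lfloor\frac{\Delta\tau}{m-1}\right\rfloor-N. \tag{1}$$

The dimension $k$ may be any integer with

$$(2\lambda+5)\Delta\ \leqslant\ k\ \leqslant\ n-(4\lambda+3)\Delta. \tag{2}$$

We call such a dimension **admissible**. Set $d=n-k+1$ and $w=d-s$.

**B. COMPUTING THE EVALUATION SET:** For $a=1,2,3$, choose $\zeta_a\in\mathbb F_p^*$ of order $m_a$, and put

$$\mathcal D_a=\{x\in\mathbb F_q^*:\ x^{Q}=\zeta_ax\},\qquad \mathcal D=\mathcal D_1\cup\mathcal D_2\cup\mathcal D_3. \tag{3}$$

**C. COMPUTING THE TARGET VECTOR:** Choose $\theta_a\in\mathbb F_q^*$ with $\theta_a^{p}=\zeta_a\theta_a$. To each cell $c$ assign the field element

$$\gamma(c)=\theta_1\theta_2\theta_3\,\zeta_1^{c_1}\zeta_2^{c_2}\zeta_3^{c_3}.$$

These $M$ elements are distinct. Define $E(z)$ and $u_0,u_1,\ldots$ by

$$E(z)=\prod_{c\in B}\bigl(1-\gamma(c)z^N\bigr),\qquad \frac1{E(z)}=\sum_{j\geqslant0}u_jz^j. \tag{4}$$

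Put $K=k+g-1$ and $Y(X)=\sum_{j=0}^{g-1}u_jX^{K-j}$. The target vector is $\underline y=(Y(x))_{x\in\mathcal D}$.

We call this the VC/BDD-RS *conversion procedure*, and we write $\mathbb C=\mathbb C_q(\mathcal D,k)$.

**Lemma 1.** *The conversion procedure is well defined, produces $|\mathcal D|=n$, and runs in deterministic polynomial time.*

*Proof.* By Linnik's theorem [16], $p\leqslant L^{O(\lambda)}$. Hence $p$, $Q$, $n$, and $\log q$ are polynomial in $\nu$, and $p$ and the $\zeta_a$ can be found by exhaustive search. Shoup's algorithm [18] constructs $\mathbb F_q$ in time polynomial in $p$ and $eM$.

If $x^Q=\zeta_ax$ in the algebraic closure of $\mathbb F_p$, then $x^{Q^M}=\zeta_a^Mx=x$. So all $Q-1$ nonzero solutions lie in $\mathbb F_q$. The sets $\mathcal D_a$ are disjoint because the $\zeta_a$ are distinct. In the same way, the solutions of $x^p=\zeta_ax$ lie in $\mathbb F_{p^M}\subseteq\mathbb F_q$. Both equations are $\mathbb F_p$-linear and can be solved by Gaussian elimination. What remains is arithmetic with polynomials of degree at most $n$. ∎

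We record some facts for later use. We have $\theta_a^{m_a}\in\mathbb F_p$, because its $(p-1)$-st power is $\zeta_a^{m_a}=1$. Since $N(p-1)=Q-1$, every nonzero $x$ in the algebraic closure satisfies

$$x\in\mathcal D_a\iff x^N\in\theta_a\mathbb F_p^*. \tag{5}$$

For $b\neq0$, the equation $x^N=b$ has $N$ distinct roots in the algebraic closure, and

$$\prod_{x^N=b}(1-xz)=1-bz^N. \tag{6}$$

Finally, $|B|\leqslant M$ and $\tau\leqslant m-1$, so (1) gives

$$(\lambda-2)\Delta\ \leqslant\ s\ \leqslant\ (\lambda+1)\Delta. \tag{7}$$

Our goal is to show that $\operatorname{dist}(\underline y,\mathbb C)$ is close to $d-g-N|B|+\Delta\operatorname{vc}(G)/m$. The upper bound uses the following estimate. It is due to Wan, rests on the Deligne-Hooley-Katz bounds, and is stated in this form in [19, Section 4.1].

> Let $p$ be prime, $1\leqslant\ell\leqslant h-3$, and $h<p$. Fix $\sigma_1,\ldots,\sigma_\ell\in\mathbb F_p$. The number of solutions in $\mathbb F_p^h$ of the system $\sum_{i=1}^h x_i^j=\sigma_j$, $1\leqslant j\leqslant\ell$, differs from $p^{h-\ell}$ by at most $\frac12(2\ell+2)^hp^{(h-\ell+1)/2}$. For any $i\neq i'$, the number of solutions with $x_i=x_{i'}$ differs from $p^{h-\ell-1}$ by at most $\frac12(2\ell+2)^{h-1}p^{(h-\ell+1)/2}$.

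Put $h_0=L+M$.

**Lemma 2.** *Let $S(Z)\in\mathbb F_p[[Z]]$ have constant term $1$, and let $h_0\leqslant h\leqslant p-1-h_0$. Then there is a set $T\subseteq\mathbb F_p^*$ of size $h$ such that*

$$\prod_{t\in T}(1-tZ)\equiv S(Z)\pmod{Z^L}.$$

*Proof.* First suppose that $h_0\leqslant h<h_0+L$, so that $h<3L$. Put $\ell=L-1$. Since $p>\ell$, Newton's identities turn the congruence into prescribed values for the first $\ell$ power sums of $T$.

Let $\mathcal E=(2L)^hp^{(h-\ell+1)/2}$. We have $h-\ell-3\geqslant M-2\geqslant M/2$ and $p>(2L)^{12\lambda}$. Therefore

$$p^{(h-\ell-3)/2}\ \geqslant\ (2L)^{3\lambda M}\ \geqslant\ (2L)^h,$$

which says that $\mathcal E\leqslant p^{h-\ell-1}$. By the quoted estimate, the power-sum system has at least $p^{h-\ell}-\mathcal E$ solutions. Each condition $x_i=x_{i'}$ holds for at most $p^{h-\ell-1}+\mathcal E$ of them. The same bound holds for each condition $x_i=0$, by the estimate with $h-1$ in place of $h$. There are at most $h^2$ conditions in all. Hence at least $p^{h-\ell-1}(p-1-2h^2)>0$ solutions have distinct nonzero coordinates.

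Next let $h_0\leqslant h\leqslant(p-1)/2$. Write $h=h'+jL$ with $j\geqslant0$ and $h_0\leqslant h'<h_0+L$, and choose a set $T'$ of size $h'$ as above. The subgroup of order $L$ in $\mathbb F_p^*$ has $(p-1)/L$ cosets. The product of $1-tZ$ over any coset is congruent to $1$ modulo $Z^L$. The set $T'$ meets fewer than $3L$ cosets, and $j+3L\leqslant(p-1)/L$. So we can add to $T'$ exactly $j$ cosets that are disjoint from it.

Finally, if $h>(p-1)/2$, take the complement of a set of size $p-1-h$ chosen for $1/S$. This works because $\prod_{t\in\mathbb F_p^*}(1-tZ)=1-Z^{p-1}$. ∎

**Lemma 3.** *For every admissible $k$,*

$$\operatorname{dist}(\underline y,\mathbb C)\ <\ d-g-N|B|+\frac{\Delta\operatorname{vc}(G)}{m-1}+N.$$

*Proof.* Let $C_1\cup C_2\cup C_3$ be a smallest vertex cover, with $C_a\subseteq V_a$. Define

$$P_a(Z)=\prod_{c\in\mathcal G\,:\,c_a\in C_a}\bigl(1-\gamma(c)Z\bigr).$$

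The product over the plane $c_1=i$ equals

$$1-\bigl(\theta_1\theta_2\theta_3\zeta_1^iZ\bigr)^{m_2m_3}.$$

Since $(\theta_2\theta_3)^{m_2m_3}\in\mathbb F_p$, this is a polynomial in $\theta_1Z$ with coefficients in $\mathbb F_p$. The other two directions are symmetric. Thus each $P_a$ is a polynomial in $\theta_aZ$ over $\mathbb F_p$, with constant term $1$.

Every marked cell lies in one of the chosen planes. Hence

$$W(z)=\frac{P_1(z^N)P_2(z^N)P_3(z^N)}{E(z)}$$

is a polynomial. Its degree $r$ satisfies

$$r=N\sum_{a=1}^3|C_a|\frac M{m_a}-N|B|\ \leqslant\ \frac{\Delta\operatorname{vc}(G)}{m-1}-N|B|\ \leqslant\ \Delta. \tag{8}$$

Let $h=\lfloor(K-r)/N\rfloor$. By (2) and (8),

$$(3\lambda+3)\Delta\ \leqslant\ K-r-N\ <\ Nh\ \leqslant\ K\ \leqslant\ n-(3\lambda+3)\Delta.$$

Dividing by $N$ gives $3h_0\leqslant h\leqslant3(p-1-h_0)$. So $h=h_1+h_2+h_3$ with each $h_a$ in the range of Lemma 2. That lemma, applied in the variable $\theta_aZ$, gives sets $T_a\subseteq\mathbb F_p^*$ of size $h_a$ with

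$$P_a(Z)\prod_{t\in T_a}(1-t\theta_aZ)\equiv1\pmod{Z^L}.$$

Let $A$ be the set of all $x$ such that $x^N\in\theta_aT_a$ for some $a$. By (5), $A$ is a subset of $\mathcal D$ of size $Nh$. By (6), the polynomial $H(z)=W(z)\prod_{x\in A}(1-xz)$ satisfies

$$H(z)\equiv1/E(z)\pmod{z^g}.$$

Its degree is $r+Nh\leqslant K$. Hence $P(X)=X^KH(1/X)$ is a polynomial of degree $K$ that vanishes on $A$ and has the same $g$ leading coefficients as $Y$.

It follows that $f=Y-P$ has degree at most $K-g=k-1$ and agrees with $\underline y$ on $A$. Therefore

$$\operatorname{dist}(\underline y,\mathbb C)\leqslant n-Nh<n-K+r+N.$$

Now use $n-K=d-g$ and (8). ∎

For the lower bound we need a fact about functions on the grid. Given an integer $t$, let $R_1,R_2,R_3$ be the operators that translate a function on $\mathcal G$ by $(0,t,t)$, $(t,0,t)$, and $(t,t,0)$, respectively.

**Lemma 4.** *Suppose that $\gcd(t,M)=1$. Let $\mu:\mathcal G\to\mathbb Z_{\geqslant0}$ be positive on every marked cell and satisfy $(R_1-1)(R_2-1)(R_3-1)\mu=0$. Then*

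$$\sum_{c\in\mathcal G}\mu(c)\ \geqslant\ \frac{M\operatorname{vc}(G)}{m+1}.$$

*Proof.* Expand $\mu$ in the complex characters $\chi_1(c_1)\chi_2(c_2)\chi_3(c_3)$ of $\mathcal G$. Each character that occurs must be fixed by some $R_a$. The operator $R_1$ multiplies a character by $\chi_2(t)\chi_3(t)$. These two factors have coprime orders, so their product is $1$ only if both are $1$. In that case $\chi_2$ and $\chi_3$ are trivial, since $\gcd(t,M)=1$. The same reasoning applies to $R_2$ and $R_3$. So each character that occurs depends on at most one coordinate, and $\mu$ is a sum of three functions of one coordinate each.

If $\mu$ is positive everywhere, its sum is at least $M$. This suffices, because $\operatorname{vc}(G)<m$. Otherwise choose a cell $c^*$ with $\mu(c^*)=0$. Let $\mu_a(i)$ be the value of $\mu$ at the cell obtained from $c^*$ by changing its $a$-th coordinate to $i$. Then the $\mu_a$ take nonnegative integer values, $\mu_a(c_a^*)=0$, and

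$$\mu(c)=\mu_1(c_1)+\mu_2(c_2)+\mu_3(c_3).$$

If $i\in V_1$ and $j\in V_2$ are adjacent, then the cell $(i,j,c_3^*)$ is marked, so $\mu_1(i)+\mu_2(j)\geqslant1$. The other pairs of parts are treated in the same way. Hence the vertices $i\in V_a$ with $\mu_a(i)>0$, for $a=1,2,3$, form a vertex cover. Each of them contributes at least $M/m_a\geqslant M/(m+1)$ to the sum of $\mu$. ∎

The next lemma is the main step of the proof.

**Lemma 5.** *For every admissible $k$,*

$$\operatorname{dist}(\underline y,\mathbb C)\ \geqslant\ d-g-N|B|+\frac{\Delta\operatorname{vc}(G)}{m+1}.$$

*Proof.* Let $\deg f<k$, and let $A\subseteq\mathcal D$ be the set on which $f$ agrees with $\underline y$. The polynomial $Y-f$ is monic of degree $K$, vanishes on $A$, and has leading coefficients $u_0,\ldots,u_{g-1}$. Reversing its coefficients gives

$$W(z)\prod_{x\in A}(1-xz)\equiv1/E(z)\pmod{z^g}$$

for a polynomial $W$ with $W(0)=1$ and $\deg W\leqslant K-|A|$. Put $U=WE$. Then

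$$U(z)\prod_{x\in A}(1-xz)\equiv1\pmod{z^g}, \tag{9}$$

and

$$n-|A|\ \geqslant\ n-K+\deg W\ =\ d-g-N|B|+\deg U.$$

So it suffices to prove that $\deg U\geqslant\Delta\operatorname{vc}(G)/(m+1)$. If $4\deg U\geqslant g$, then $\deg U\geqslant\Delta$ and we are done. Assume from now on that $4\deg U<g$.

We work over the algebraic closure $\overline{\mathbb F}_p$. For $a=1,2,3$, define a ring automorphism $\Phi_a$ of $\overline{\mathbb F}_p[[z]]$ by

$$\Phi_a\Bigl(\sum_jv_jz^j\Bigr)=\sum_jv_j^{\,Q}\zeta_a^{-j}z^j.$$

These maps commute, since $\zeta_a^Q=\zeta_a$. They preserve degrees of polynomials and congruences modulo $z^g$. Moreover,

$$\Phi_a(1-\beta z)=1-\varphi_a(\beta)z,\qquad\text{where }\ \varphi_a(\beta)=\zeta_a^{-1}\beta^Q.$$

The map $\varphi_a$ is a permutation of $\overline{\mathbb F}_p^{\,*}$, and by (3) it fixes every point of $\mathcal D_a$.

On the multiplicative group of series with constant term $1$, let $\partial_aS=\Phi_a(S)/S$. The $\partial_a$ are commuting homomorphisms. Put $\partial=\partial_1\partial_2\partial_3$. For each $x\in\mathcal D$, one of the $\partial_a$ sends $1-xz$ to $1$, and hence so does $\partial$. Applying $\partial$ to (9) therefore removes the set $A$ altogether and leaves $\partial U\equiv1\pmod{z^g}$. Written out, this is

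$$\Phi_1\Phi_2\Phi_3U\cdot\Phi_1U\cdot\Phi_2U\cdot\Phi_3U\ \equiv\ \Phi_1\Phi_2U\cdot\Phi_1\Phi_3U\cdot\Phi_2\Phi_3U\cdot U\pmod{z^g}.$$

Both sides are polynomials of degree $4\deg U<g$, so they are equal.

For $\beta\neq0$, let $\operatorname{mult}(\beta)$ be the multiplicity of the factor $1-\beta z$ in $U$. For $I\subseteq\{1,2,3\}$, let $\varphi_I$ be the composition of the $\varphi_a$ with $a\in I$. Comparing the multiplicities on the two sides, we obtain

$$\sum_{I\subseteq\{1,2,3\}}(-1)^{|I|}\operatorname{mult}\bigl(\varphi_I^{-1}(\beta)\bigr)=0\qquad\text{for all }\beta\neq0. \tag{10}$$

Now consider the set

$$\Gamma=\{\beta\ :\ \beta^N=\gamma(c)\text{ for some }c\in\mathcal G\}.$$

It has $NM$ elements, and is the disjoint union of $N$ cosets of the group of $M$-th roots of unity. Since $\gcd(N,M)=1$, the relation $\beta^N=\gamma(c)$ identifies each of these cosets with $\mathcal G$.

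Every $\beta\in\Gamma$ satisfies $\beta^{Q-1}=\gamma(c)^{p-1}=\zeta_1\zeta_2\zeta_3$. So $\varphi_1$ acts on $\Gamma$ as multiplication by $\zeta_2\zeta_3$. It preserves each coset and translates the corresponding cell by $(0,N,N)$. Likewise, $\varphi_2$ and $\varphi_3$ translate by $(N,0,N)$ and $(N,N,0)$.

Restrict $\operatorname{mult}$ to one coset and regard it as a function on $\mathcal G$. It is positive on the marked cells, by (6) and the fact that $E$ divides $U$. By (10), it satisfies the difference equation of Lemma 4 with $t=-N$. Summing the conclusion of that lemma over the $N$ cosets gives

$$\deg U\ \geqslant\ \sum_{\beta\in\Gamma}\operatorname{mult}(\beta)\ \geqslant\ \frac{NM\operatorname{vc}(G)}{m+1},$$

as required. ∎

**Corollary 6.** *Let $k$ be admissible. If $\{G,\tau\}$ is a YES instance, then $\operatorname{dist}(\underline y,\mathbb C)\leqslant w$. If it is a NO instance, then $\operatorname{dist}(\underline y,\mathbb C)\geqslant w+\eta\Delta/2$. In both cases, $\operatorname{dist}(\underline y,\mathbb C)\leqslant d-(\lambda-2)\Delta$.*

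*Proof.* The first claim follows from Lemma 3 and (1), since distances are integers. The last claim follows from Lemma 3 and $\operatorname{vc}(G)\leqslant m-1$. For a NO instance, Lemma 5 gives

$$\operatorname{dist}(\underline y,\mathbb C)-w\ \geqslant\ \Delta\left(\frac{\eta\nu}{m+1}-\frac{2\tau}{m^2-1}-\frac1M\right).$$

Since $\nu<m\leqslant\nu+2e$ and $\tau\leqslant\nu$, the expression in parentheses tends to $\eta$ as $\nu\to\infty$. ∎

It remains to choose the constants and the dimension. For large $\nu$, the definitions in Step A give

$$\frac\Delta n=\frac{M}{3(p-1)}=o(1),\qquad \Delta\geqslant M\left(\frac n3\right)^{1-1/e},\qquad \log_2q=eM\log_2p\leqslant p\leqslant n^{1/e}. \tag{11}$$

**Theorem 7.** *For every rational $\rho\in(3/4,1)$, BDD-RS($\rho$) is NP-complete. Moreover, there is a constant $c=c(\rho)>0$ such that it is NP-hard to distinguish*

$$\operatorname{dist}(\underline y,\mathbb C)\leqslant\rho d\qquad\text{from}\qquad\operatorname{dist}(\underline y,\mathbb C)>(\rho+c)d.$$

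*For every fixed $\varepsilon>0$, this holds even for codes with $d\geqslant n^{1-\varepsilon}$ and $q\leqslant2^{n^\varepsilon}$. The reductions are deterministic many-one reductions.*

*Proof.* The problem is in NP, since a nearby codeword is a certificate. Choose $e\geqslant1/\varepsilon$. Because $1-\rho<1/4$, we can choose $\lambda$ so large that

$$(1-\rho)(4\lambda+4)\leqslant\lambda-2. \tag{12}$$

The number $s$ in (1) does not depend on $k$. So we may set

$$d=\left\lfloor\frac{s}{1-\rho}\right\rfloor,\qquad k=n-d+1.$$

Then $s-1<(1-\rho)d\leqslant s$, and therefore $w=d-s=\lfloor\rho d\rfloor$. By (7) and (12),

$$(4\lambda+4)\Delta\ \leqslant\ d\ \leqslant\ \frac{(\lambda+1)\Delta}{1-\rho}.$$

Together with $\Delta=o(n)$, this shows that $k$ is admissible.

By Corollary 6, a YES instance gives distance at most $\rho d$. A NO instance gives distance greater than $\rho d-1+\eta\Delta/2$. For large $\nu$, this is at least $(\rho+c)d$ with

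$$c=\frac{\eta(1-\rho)}{4(\lambda+1)}.$$

The bounds on $d$ and $q$ follow from (11), and the running time from Lemma 1. ∎

# 3. Hardness of BDD-RS with preprocessing

A decoder is usually built for one code and then used on many received words. Following Bruck and Naor [6], we model unlimited preprocessing by allowing a separate circuit for each code.

Our reduction adapts easily to this setting. The field and the evaluation set depend only on $\nu$. The graph affects the code only through our choice of $k$, and we now remove that dependence.

**Theorem 8.** *For every $\rho\in(3/4,1)$ there are a constant $c>0$ and an explicit sequence of Reed-Solomon codes $\mathbb C_1,\mathbb C_2,\ldots$ with the following property. Unless $\mathrm{NP}\subseteq\mathrm P/\mathrm{poly}$, no family of polynomial-size circuits, given any $\underline y$ within distance $\rho\,d(\mathbb C_i)$ of $\mathbb C_i$, outputs a codeword at distance at most $(1+c)\operatorname{dist}(\underline y,\mathbb C_i)$ from $\underline y$.*

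*Proof.* Take $e=5$ and $\lambda$ as in (12). For each large $\nu$, use the admissible dimension $k=n-(4\lambda+3)\Delta$. The resulting code depends only on $\nu$, has length polynomial in $\nu$, and has $d\leqslant(4\lambda+4)\Delta$.

By (12) and the last claim of Corollary 6, every target vector produced by the conversion procedure lies within distance $\rho d$ of the code. So the supposed circuits apply to it.

Put $c=\eta/(9\lambda+9)$. On a YES instance, the circuit returns a codeword at distance at most

$$(1+c)w\leqslant w+cd<w+\eta\Delta/2.$$

On a NO instance, no codeword is that close. Running the conversion procedure, applying the circuit, and measuring the distance would thus solve GAP TRIPARTITE VERTEX COVER with circuits of polynomial size. ∎

# 4. Discussion and open problems

We first state the limits of these results. The codes in Theorems 7 and 8 have rate tending to $1$, although their distance can be as large as $n^{1-\varepsilon}$. As in [11, 13, 19], the field has superpolynomial size and the evaluation set is a small part of it. The proof uses subfields in an essential way, so it says nothing about prime fields or about full-length codes.

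---

Corollary 6 holds for every admissible dimension, so it also applies at other rates. At constant rate, it raises the exponent in the result of Wan and Zhang [19] from $1/2-\varepsilon$ to $1-\varepsilon$, and it allows an additive approximation error of the same order.

**Corollary 9.** *Fix a rational $R\in(0,1)$ and $\varepsilon>0$. Given a Reed-Solomon code $\mathbb C$ of dimension $k=\lfloor Rn\rfloor$, a vector $\underline y$, and a radius $w\leqslant n-k-n^{1-\varepsilon}$, it is NP-hard to distinguish $\operatorname{dist}(\underline y,\mathbb C)\leqslant w$ from $\operatorname{dist}(\underline y,\mathbb C)\geqslant w+n^{1-\varepsilon}$.*

*Proof.* Take $\lambda=4$ and $e\geqslant1/\varepsilon$. The dimension is admissible because $\Delta=o(n)$. By (7), $w\leqslant n-k+1-2\Delta$. By (11), $\Delta/n^{1-\varepsilon}\to\infty$. Now apply Corollary 6. ∎

At low rate, the natural measure is the number of agreements. The results of [11, 13, 19] concern $(1+o(1))k$ agreements.

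**Corollary 10.** *Fix $\kappa<3/2$. Given $n$ points of $\mathbb F_q^2$ with distinct first coordinates, and integers $k$ and $t\geqslant\kappa k$, it is NP-hard to decide whether a polynomial of degree less than $k$ passes through at least $t$ of the points. The largest number of points on such a polynomial is NP-hard to approximate within some constant factor greater than $1$.*

*Proof.* Take $e=5$, $k=(2\lambda+5)\Delta$, and $t=n-w=k-1+s$. By (7),

$$(3\lambda+3)\Delta-1\ \leqslant\ t\ \leqslant\ (3\lambda+6)\Delta.$$

So $t\geqslant\kappa k$ when $\lambda$ is large. By Corollary 6, the best agreement is at least $t$ for a YES instance and at most $t-\eta\Delta/2$ for a NO instance. ∎

---

We close with two open problems. First, BDD-RS($\rho$) is in P for $\rho<1/2$ and NP-complete for $\rho>3/4$, and we do not know where the transition lies. Our construction with $j$ cosets would use about $jg$ errors in a code of distance about $(j+1)g$. Two cosets would therefore give the ratio $2/3$. However, the covering problem that arises is then bipartite vertex cover, which is easy. Lowering the threshold to $1/2$ would show that, at high rate, classical unique decoding is essentially optimal.

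Second, Corollary 9 stops short of a gap that is linear in $n$. Over prime fields of polynomial size, the algorithms of [5, 14, 15] rule out NP-hardness at a linear gap unless $\mathrm P=\mathrm{NP}$. Whether such hardness holds in small characteristic remains unknown.

# References

[1] P. Alimonti and V. Kann, Some APX-completeness results for cubic graphs, *Theoret. Comput. Sci.* 237, 2000.

[2] O. Alrabiah, R. Goyal, and V. Guruswami, Combinatorial limitations of list-decoding Reed-Solomon codes, arXiv:2611.07607, 2026.

[3] E. Ben-Sasson, S. Kopparty, and J. Radhakrishnan, Subspace polynomials and limits to list decoding of Reed-Solomon codes, *IEEE Trans. Inform. Theory* 56, 2010.

[4] P. Berman and M. Karpinski, On some tighter inapproximability results, *Proc. ICALP*, 1999.

[5] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, and K. Z. Zheng, Algorithmic list decoding of Reed-Solomon codes up to capacity, arXiv:2609.08005, 2026.

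[6] J. Bruck and M. Naor, The hardness of decoding linear codes with preprocessing, *IEEE Trans. Inform. Theory* 36, 1990.

[7] Q. Cheng and D. Wan, On the list and bounded distance decodability of Reed-Solomon codes, *SIAM J. Comput.* 37, 2007.

[8] Q. Cheng and D. Wan, Complexity of decoding positive-rate primitive Reed-Solomon codes, *IEEE Trans. Inform. Theory* 56, 2010.

[9] N. G. de Bruijn, On the factorization of cyclic groups, *Indag. Math.* 15, 1953.

[10] I. Dumer, D. Micciancio, and M. Sudan, Hardness of approximating the minimum distance of a linear code, *IEEE Trans. Inform. Theory* 49, 2003.

[11] V. Gandikota, B. Ghazi, and E. Grigorescu, NP-hardness of Reed-Solomon decoding, and the Prouhet-Tarry-Escott problem, *SIAM J. Comput.* 47, 2018.

[12] V. Guruswami and M. Sudan, Improved decoding of Reed-Solomon and algebraic-geometry codes, *IEEE Trans. Inform. Theory* 45, 1999.

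[13] V. Guruswami and A. Vardy, Maximum-likelihood decoding of Reed-Solomon codes is NP-hard, *IEEE Trans. Inform. Theory* 51, 2005; arXiv:cs/0405005.

[14] P. Harsha, M. Kumar, and R. Saptharishi, Reed-Solomon codes at capacity: algorithmic list-decoding and proximity gaps, arXiv:2610.08610, 2026.

[15] F. G. Jeronimo, Algorithmic list decoding at capacity and optimal proximity gaps for Reed-Solomon codes, arXiv:2609.05870, 2026.

[16] Yu. V. Linnik, On the least prime in an arithmetic progression I, *Mat. Sbornik* 15, 1944.

[17] W. W. Peterson, Encoding and error-correction procedures for the Bose-Chaudhuri codes, *IRE Trans. Inform. Theory* 6, 1960.

[18] V. Shoup, New algorithms for finding irreducible polynomials over finite fields, *Math. Comp.* 54, 1990.

[19] D. Wan and J. Zhang, NP-hardness of bounded distance decoding for Reed-Solomon codes, arXiv:2609.29120, 2026.
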